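\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{Pr}}
\newcommand{\Ent}{\mathbf{Ent}}
\newcommand{\Var}{\mathbf{Var}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Tmix}{T_{\mathrm{mix}}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Ex}{\mathrm{Ex}}

\title{Reconstruction Is the Computational Threshold\\ for Colorings of Sparse Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Take a graph of maximum degree $\Delta$ in which every subgraph has a vertex of degree at most $D$. How many colors are needed to generate a random $k$-coloring efficiently? On the complete tree, the Glauber dynamics is known to slow down at the reconstruction threshold $k\sim\Delta/\ln\Delta$. Worst-case complexity, on the other hand, is usually governed by the uniqueness threshold $k\sim\Delta$.

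We prove that for all $D\ge2$, as $\Delta/D\to\infty$, there is a sharp computational transition at $k\sim\Delta/\ln(\Delta/D)$. Above it, the Glauber dynamics on every such graph has relaxation time $O(e^{\Delta/k}n)$, which is optimal up to an absolute constant, and colorings can be sampled and approximately counted in polynomial time. Below it, approximating the number of colorings is NP-hard, even within an exponential factor. For $2\le D\le\Delta^{o(1)}$ the transition is, to first order, the reconstruction threshold. In particular, the dynamics has linear relaxation time on all bounded-degree planar graphs down to that threshold. The proof of the spectral gap combines a Bochner identity with an entropy inequality that controls frozen vertices.
\end{abstract}

\noindent\textbf{Key words.} Reconstruction, random colorings, Glauber dynamics, computational phase transition

\section{Introduction}

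The uniform distribution on $k$-colorings of the $\Delta$-ary tree has two phase transitions. The effect of the \emph{worst} coloring of the leaves on the root vanishes exactly when $k\ge\Delta+2$ \cite{Jonasson}. This is the uniqueness threshold. For large $\Delta$, the effect of a \emph{typical} coloring of the leaves vanishes when $k\ge(1+\eps)\Delta/\ln\Delta$ \cite{BVVW,Sly09}, and persists when $k\le(1-\eps)\Delta/\ln\Delta$ \cite{MP}. This is the reconstruction threshold.

Uniqueness has a well-established algorithmic meaning. For the hard-core model it separates efficient approximate counting from NP-hardness on graphs of bounded degree \cite{Weitz,Sly10}, and for colorings hardness is known for even $k$ with $4\le k<\Delta$ \cite{GSV}. Bhatnagar, Vera, Vigoda and Weitz \cite{BVVW} were motivated by the expectation that reconstruction, too, controls the efficiency of local algorithms. The evidence has come mainly from complete trees and random graphs. We show that reconstruction is also a \emph{worst-case} threshold, for the class of sparse graphs.

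\begin{definition}
A graph is \emph{$D$-degenerate} if its vertices can be ordered so that each has at most $D$ earlier neighbors. Given such an order, the earlier neighbors of a vertex are its \emph{parents} and the later ones are its \emph{children}.
\end{definition}

Forests are $1$-degenerate and planar graphs are $5$-degenerate. Every class with bounded arboricity or an excluded minor has bounded degeneracy. The degeneracy is also at most the spectral radius.

Let $G=(V,E)$ have $n$ vertices, let $\Omega$ be its set of proper colorings $\sigma:V\to[k]$, and let $Z(G)=|\Omega|$. A step of the \emph{Glauber dynamics} on $\Omega$ is as follows:
\begin{itemize}
\item Pick a vertex $v$ and a color $c$ uniformly at random.
\item If no neighbor of $v$ has color $c$, give $v$ color $c$. Otherwise do nothing.
\end{itemize}
In the \emph{heat-bath} version, $c$ is uniform among the colors absent from the neighbors of $v$. We write $\gamma$ for the spectral gap, so that $1/\gamma$ is the relaxation time, and $\Tmix$ for the mixing time.

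On complete trees, a block version of this chain mixes in $O(n\log n)$ steps when $k\ge(1+\eps)\Delta/\ln\Delta$ \cite{BVVW}. Sly and Zhang \cite{SZ} proved this for the single-site chain. For $k=C\Delta/\ln\Delta$ with $C<1$, the relaxation time on the complete tree is $n^{1/C+o_\Delta(1)}$ \cite{TVVY}. Hayes, Vera and Vigoda \cite{HVV} proved polynomial mixing on planar graphs for $k>100\Delta/\log\Delta$, and suggested that reconstruction may be the true threshold for rapid mixing there.

Our first theorem applies to every $D$-degenerate graph. None of its parameters needs to be bounded.

\begin{theorem}\label{th:gap}
Let $D\ge1$ and $k\ge3D$, and let $G$ be a $D$-degenerate graph of maximum degree at most $\Delta$. If
\begin{equation}\label{eq:hyp}
ke^{-\Delta/k}\ \ge\ 10^6\,D\ln(k/D),
\end{equation}
then both versions of the Glauber dynamics satisfy
\[
\gamma\ \ge\ \frac{e^{-\Delta/k}}{800\,n}
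\qquad\text{and}\qquad
\Tmix=O\big(e^{\Delta/k}n^2\ln k\big).
\]
\end{theorem}

The quantity $ke^{-\Delta/k}$ is roughly the number of colors missed by $\Delta$ independent neighbors. For the first version of the dynamics, the bound on $\gamma$ is sharp up to the factor $800$ (see Section~\ref{sec:left}). Our second theorem shows that no algorithm can go substantially further.

\begin{theorem}\label{th:hard}
For every $\eps>0$ there is $K(\eps)$ such that the following holds whenever $D\ge2$, $k\ge KD$ and $\Delta\ge(1+\eps)k\ln(k/D)$. For some $c=c(k,D,\eps)>0$, it is NP-hard to approximate $Z(G)$ within a factor $e^{cn}$ on $D$-degenerate graphs of maximum degree at most $\Delta$.
\end{theorem}

\begin{corollary}\label{cor:threshold}
For every $\eps>0$ there is $K(\eps)$ such that for all $D\ge2$ and $k\ge KD$, the following hold for $D$-degenerate graphs of maximum degree at most $\Delta$.
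\begin{enumerate}
\item If $\Delta\le(1-\eps)k\ln(k/D)$, the Glauber dynamics is a polynomial-time approximate sampler, and $Z(G)$ has an FPRAS.
\item If $\Delta\ge(1+\eps)k\ln(k/D)$, there is neither such a sampler nor an FPRAS, unless $\mathrm{NP}=\mathrm{RP}$.
\end{enumerate}
\end{corollary}

Thus the transition is at $k\sim\Delta/\ln(\Delta/D)$. It is the reconstruction threshold whenever $2\le D\le\Delta^{o(1)}$. Moreover, $o(\Delta)$ colors suffice for sampling as soon as the degeneracy is $o(\Delta)$. For planar graphs, Theorem~\ref{th:gap} and the lower bound of \cite{TVVY} show that the relaxation time changes from linear to superlinear at $k\sim\Delta/\ln\Delta$.

\begin{remark}[Comparison with earlier work]
The closest result is \cite{HVV}. For planar graphs with $k>100\Delta/\log\Delta$, it gives $\Tmix=O(n^3\log^9n)$ for the Glauber dynamics, and $O(n\log n\log\Delta)$ updates for a level-by-level variant. For graphs of spectral radius at most $\Delta^{1-\eps}/2$, it gives $\Tmix=O(n\log n)$ when $k>4\eps^{-1}\Delta/\ln\Delta$, provided $\Delta=\Omega(\log^{1+\eps}n)$. Theorem~\ref{th:gap} covers the latter graphs with $k\ge(1+o(1))\eps^{-1}\Delta/\ln\Delta$ and no relation between $\Delta$ and $n$, though with a larger mixing time. We know of no earlier sampler with $k\le\Delta$ for all $2$-degenerate graphs of bounded degree.

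Recent results for graphs of girth at least $7$ or $5$ \cite{JMV,CL} require $k\ge(1+\eps)\Delta$. Galanis and Zhang \cite{GalZ} sample colorings of $G(n,d/n)$ with $d/\log d$ colors, by a different algorithm that uses the randomness of the graph. Guo and Zhang \cite{GuoZ} show that approximately counting $k$-colorings of planar graphs, with no degree restriction, is NP-hard for each $k\ge4$.
\end{remark}

Three questions remain open here. We obtain the optimal relaxation time, but we do not prove $\Tmix=O(n\log n)$. We match the reconstruction threshold only to first order. Finally, the hard instances of Theorem~\ref{th:hard} are not planar.

\section{Proof outline and organization}

Let $\cL$ be the generator of the dynamics. To bound the gap, it suffices to bound $\|\cL f\|^2$ below by a multiple of the Dirichlet form. Expanding the square gives positive terms from pairs of moves at one vertex and from pairs of commuting moves. It also gives terms of unknown sign from pairs in which two adjacent vertices ask for the same color. This is the Bochner method of Boudou, Caputo, Dai Pra and Posta \cite{BCDP}. It has been applied to hard-core systems in \cite{KKO,GJMPPS,GuoZ}. Chen and Liu \cite{CL} applied it to colorings, retaining some of the commuting terms to offset the negative ones.

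When $k<\Delta$, the resulting bound fails configuration by configuration, for two reasons. A vertex may have almost no available colors, and one color may be available at too many of its children. Such defects can occur at positive density. We show that the gradient of $f$ cannot concentrate on them without making the commuting terms large.

Section~\ref{sec:starved} treats the first defect. As in the unbiasing colorings of \cite{BVVW} and the level sets of \cite{HVV}, a vertex recovers its colors once most of its children have done so. We express this by a potential function that contracts in one sweep from \emph{any} starting coloring. The variational formula for entropy \cite{DV} then turns the contraction into a functional inequality. Section~\ref{sec:gap} treats the second defect by a counting argument and proves Theorem~\ref{th:gap}.

In Section~\ref{sec:hard} we prove Theorem~\ref{th:hard}. Common children attract their parents to the same colors, and beyond the threshold this attraction outweighs the entropy of the parents. As in \cite{Sly10,GSV}, the resulting ordered phase can encode an optimization problem. Section~\ref{sec:left} contains the remaining proofs.

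\section{Starved vertices}\label{sec:starved}

In this section and the next we assume the hypotheses of Theorem~\ref{th:gap} and fix a degeneracy order. Put
\[
L=\ln(k/D),\qquad \ell=ke^{-\Delta/k}/50 .
\]
From \eqref{eq:hyp} and $\ln k=L+\ln D\le DL$ we get
\begin{equation}\label{eq:par}
L\ge10,\qquad \Delta\le kL,\qquad k\ge10^6DL,\qquad \ell\ge20000\,DL\ge20000\ln k .
\end{equation}

Let $A_\sigma(v)$ be the set of colors that $\sigma$ does not use on the neighbors of $v$. It contains $\sigma(v)$. A \emph{move} is a triple $m=(w,b,c)$ consisting of a vertex and two distinct colors. It can be performed on
\[
\Omega_m=\{\sigma\in\Omega:\ \sigma(w)=b,\ c\in A_\sigma(w)\}.
\]
For $g:\Omega_m\to\mathbb{R}$ let $\|g\|^2=\sum_{\sigma\in\Omega_m}g(\sigma)^2$, and define
\[
\cE_m(g)=\sum_{\{\sigma,\sigma'\}}\big(g(\sigma)-g(\sigma')\big)^2,
\qquad
Q_m(g)=\sum_{\sigma\in\Omega_m}|A_\sigma(w)|\,g(\sigma)^2+\cE_m(g).
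\]
The first sum is over unordered pairs in $\Omega_m$ that differ at exactly one vertex. The main result of this section says that, inside $Q_m$, we may act as if $w$ always had many available colors.

\begin{theorem}\label{th:hardy}
For every move $m$ and every $g:\Omega_m\to\mathbb{R}$, we have $Q_m(g)\ge\frac{\ell}{4}\|g\|^2$.
\end{theorem}

Fix $m=(w,b,c)$ for the rest of the section. Let $F_\sigma(v)$ be the set of colors that $\sigma$ does not use on the \emph{children} of $v$. Call $v$ \emph{starved} if $|F_\sigma(v)|<\ell$, and \emph{exposed} if more than $k/L$ of its children are starved. Denote the sets of starved and exposed vertices by $\St(\sigma)$ and $\Ex(\sigma)$.

A \emph{sweep} visits the vertices after $w$ in the degeneracy order, so parents come before children. On reaching $y$, it does nothing if $y$ is starved. Otherwise it recolors $y$ uniformly among the colors that keep the coloring in $\Omega_m$. We write $\sigma'$ for the outcome of a sweep started at $\sigma\in\Omega_m$.

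When the sweep reaches $y$, the children of $y$ still have their original colors. So the vertices that are recolored are exactly those after $w$ that are not starved in $\sigma$. Each such $y$ chooses from $F_\sigma(y)$ with at most $D+1$ colors removed, namely those of its parents and possibly $c$. Hence, given the past, $y$ takes color $a$ with probability at most
\begin{equation}\label{eq:p}
p_y(a)=\frac{\one[a\in F_\sigma(y)]}{|F_\sigma(y)|-D-1},
\end{equation}
and this bound depends on $\sigma$ alone.

\subsection{The effect of one sweep}

\begin{lemma}\label{lem:sweep}
Let $T$ be a nonempty set of vertices, none earlier than $w$ and none exposed in $\sigma$. Then, with $d=\min\{D,|T|\}$,
\[
\Prob[T\subseteq\St(\sigma')]\le e^{-\ell|T|/d}.
\]
\end{lemma}

\begin{proof}
Fix $v\in T$ and call its non-starved children \emph{active}. At any stage of the sweep, let $U$ be the set of colors used neither by a starved child of $v$ nor by an active child already visited. Define
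\[
\pi(a)=\prod_{y}\big(1-p_y(a)\big),\qquad \Phi_v=\prod_{a\in U}\big(1-\pi(a)/2\big),
\]
where $y$ ranges over the active children not yet visited.

We first bound the initial value of $\Phi_v$. Initially $|U|\ge(1-1/L)k$. For an active $y$ with $|F_\sigma(y)|=s\ge\ell$, we have
\[
-\sum_a\ln\big(1-p_y(a)\big)\le\frac{s}{s-D-2}\le\frac1{1-1/L}.
\]
As in \cite{DF,BVVW}, the inequality of the arithmetic and geometric means gives
\[
\sum_{a\in U}\pi(a)\ \ge\ (1-1/L)\,k\exp\Big(-\frac{\Delta}{k(1-1/L)^2}\Big)\ \ge\ 0.9\,e^{-2.35}\,ke^{-\Delta/k}\ \ge\ 4\ell .
\]
Here we used $\Delta/k\le L$, and $L((1-1/L)^{-2}-1)\le2.35$ for $L\ge10$. So initially $\Phi_v\le e^{-2\ell}$. At the end $\Phi_v=2^{-|F_{\sigma'}(v)|}$, which is at least $e^{-\ell}$ if $v\in\St(\sigma')$.

Next we check that $\Phi_v$ is a supermartingale. Suppose that the active child $y$ is visited, and write $\pi(a)=(1-p_y(a))\pi'(a)$. By \eqref{eq:p}, the conditional expectation of the new value is at most
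\begin{align*}
\prod_{a\in U}\Big(1-\frac{\pi'(a)}2\Big)\cdot\Big(1+\sum_{a\in U}\frac{p_y(a)\pi'(a)/2}{1-\pi'(a)/2}\Big)
\le\prod_{a\in U}\Big(1-\frac{\pi'(a)}2+\frac{p_y(a)\pi'(a)}2\Big)=\Phi_v .
\end{align*}

A visit changes at most $d$ of the variables $\Phi_v$, $v\in T$. By H\"older's inequality, $\prod_{v\in T}\Phi_v^{1/d}$ is therefore a supermartingale too (compare \cite{Finner}). Markov's inequality finishes the proof.
\end{proof}

We now define the potential. A \emph{witness} is a subtree $W$ of $G$ rooted at $w$, all of whose edges lead from parents to children, in which every vertex has either no children or at least $k/(2L)$. We identify $W$ with its vertex set when counting its elements. Let
\[
\Psi(\sigma)=\max\Big\{0,\ \max_W\Big(|W\cap\St(\sigma)|-\frac{|W|}2\Big)\Big\}.
\]
Taking $w$ together with its starved children shows that
\begin{equation}\label{eq:exposed}
w\in\Ex(\sigma)\quad\Longrightarrow\quad\Psi(\sigma)\ge\tfrac12(k/L-1)\ge4D .
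\end{equation}

\begin{lemma}\label{lem:drift}
Let $\lambda=\ell/D$. For every $\sigma\in\Omega_m$, we have $\E\,e^{\lambda\Psi(\sigma')}\le2e^{\lambda\Psi(\sigma)/2}$.
\end{lemma}

\begin{proof}
Let $W$ be a witness. Go through the vertices of $W\cap\Ex(\sigma)$ one by one. If such a vertex has at least $k/(2L)$ starved children outside the current tree, attach all of them to it. The result is a witness $W'$ with $W'\setminus W\subseteq\St(\sigma)$, and each vertex of $W\cap\Ex(\sigma)$ has at least $k/(2L)$ of its starved children in $W'$. Since a vertex has at most $D$ parents,
\[
\frac{k}{2LD}\,|W\cap\Ex(\sigma)|\ \le\ |W'\cap\St(\sigma)|\ \le\ 2\Psi(\sigma)+|W|.
\]
The second inequality holds because $|W'|\le|W|+|W'\cap\St(\sigma)|$. By \eqref{eq:par}, it follows that $|W\cap\Ex(\sigma)|\le\Psi(\sigma)/2+|W|/4$.

Let $X_W=|(W\setminus\Ex(\sigma))\cap\St(\sigma')|$. We have shown that
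\[
|W\cap\St(\sigma')|-|W|/2\ \le\ \Psi(\sigma)/2+X_W-|W|/4 .
\]
By Lemma~\ref{lem:sweep},
\[
\E\,e^{\lambda X_W}\le\sum_{T\subseteq W\setminus\Ex(\sigma)}e^{\lambda|T|}\,\Prob[T\subseteq\St(\sigma')]\le2^{|W|}.
\]

A witness with $j$ vertices has one of at most $4^j$ sequences of out-degrees in breadth-first order. A vertex of out-degree $i\ge k/(2L)$ chooses its children in at most $\binom{\Delta}{i}\le(2eL^2)^i$ ways. So there are at most $(8eL^2)^j$ witnesses with $j$ vertices. Bounding the maximum in $\Psi(\sigma')$ by a sum,
\[
\E\,e^{\lambda\Psi(\sigma')}\le e^{\lambda\Psi(\sigma)/2}\Big(1+\sum_{j\ge1}\big(16eL^2e^{-\lambda/4}\big)^j\Big)\le2e^{\lambda\Psi(\sigma)/2},
\]
because $\lambda\ge20000L$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:hardy}}

Assume $g\ne0$, and let $\nu(\sigma)=g(\sigma)^2/\|g\|^2$. The next lemma says that if $\cE_m(g)$ is small, then $\nu$ inherits every bound that holds after a sweep. Write $S\phi(\sigma)=\E\,\phi(\sigma')$.

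\begin{lemma}\label{lem:dv}
For every $\phi:\Omega_m\to\mathbb{R}$,
\[
\E_\nu\phi\le I+\E_\nu\ln\big(Se^{\phi}\big),
\qquad\text{where}\quad I=\frac{4\ln k}{\ell}\cdot\frac{\cE_m(g)}{\|g\|^2}.
\]
\end{lemma}

\begin{proof}
For a vertex $y$ after $w$, partition $\Omega_m$ into fibers on which all colors except that of $y$ are fixed. Whether $y$ is starved is constant on each fiber. The step of the sweep at $y$ is an operator $S_y$, which averages over the fibers where $y$ is not starved and is the identity on the others.

On each fiber $O$ of the first kind, apply the inequality $\E_\rho\phi\le\mathrm{KL}(\rho\,\|\,u)+\ln\E_ue^\phi$, with $\rho=\nu(\cdot\mid O)$ and $u$ uniform on $O$. This gives
\[
\E_\nu\phi\le I_y+\E_\nu\ln\big(S_ye^\phi\big),\qquad I_y=\frac1{\|g\|^2}\sum_O|O|\,\Ent_u(g^2),
\]
with the sum over fibers of the first kind. Apply this inequality repeatedly, starting from the last vertex of the sweep. We obtain $\E_\nu\phi\le\sum_yI_y+\E_\nu\ln(Se^\phi)$.

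It remains to bound $\sum_yI_y$. A fiber of the first kind has size $r$ with $\ell/2\le r\le k$. The logarithmic Sobolev inequality for the uniform measure on $r$ points \cite[Theorem A.1]{DSC} states that
\[
\Ent_u(g^2)\le\frac{\ln(r-1)}{1-2/r}\Var_u(g),
\]
and the constant is at most $2\ln k$. The pairs inside $O$ contribute $r^2\Var_u(g)$ to $\cE_m(g)$, and each pair lies in only one fiber. Hence $\sum_yI_y\le I$.
\end{proof}

We apply the lemma twice. With $\phi=\lambda\Psi$, Lemma~\ref{lem:drift} gives $\lambda\E_\nu\Psi\le I+1+\frac\lambda2\E_\nu\Psi$. By \eqref{eq:exposed},
\[
\nu(w\text{ is exposed})\le\frac{\E_\nu\Psi}{4D}\le\frac{I+1}{2\ell}.
\]
Now take $\phi=\ell\cdot\one[w\text{ is starved}]$. By Lemma~\ref{lem:sweep} with $T=\{w\}$, we have $Se^\phi\le2$ wherever $w$ is not exposed. Everywhere else $Se^\phi\le e^\ell$. Therefore
\[
\nu(w\text{ is starved})\le\frac{I+1}{\ell}+\nu(w\text{ is exposed})\le\frac{2(I+1)}\ell\le\frac{\cE_m(g)}{\ell\,\|g\|^2}+\frac12,
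\]
where the last step uses \eqref{eq:par}. If $w$ is not starved, then $|A_\sigma(w)|\ge\ell-D\ge\ell/2$. Hence
\[
\sum_{\sigma\in\Omega_m}|A_\sigma(w)|\,g(\sigma)^2\ \ge\ \frac\ell4\|g\|^2-\frac12\cE_m(g),
\]
and the theorem follows. \qed

\section{Spectral gap}\label{sec:gap}

For $c\in A_\sigma(v)$, let $\sigma^{v,c}$ be $\sigma$ with $v$ recolored $c$, and put $\nabla_{v,c}f(\sigma)=f(\sigma^{v,c})-f(\sigma)$. The transition matrix of the Glauber dynamics is $\mathrm{Id}+\cL/(nk)$, where
\[
\cL f(\sigma)=\sum_v\sum_{c\in A_\sigma(v)}\nabla_{v,c}f(\sigma).
\]
For a move $m=(w,b,c)$, let $g_m$ be the restriction of $\nabla_{w,c}f$ to $\Omega_m$. Then
\begin{equation}\label{eq:dir}
-\sum_{\sigma\in\Omega}f(\sigma)\,\cL f(\sigma)=\frac12\sum_m\|g_m\|^2 .
\end{equation}
The following form of the Bochner identity is proved in Section~\ref{sec:left}.

\begin{lemma}\label{lem:bochner}
For every $f:\Omega\to\mathbb{R}$, we have $\sum_\sigma(\cL f(\sigma))^2=\frac12\sum_mQ_m(g_m)+\mathcal{C}$, where
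\[
\mathcal{C}=2\sum_\sigma\sum_{\{u,w\}\in E}\ \sum_{c\in A_\sigma(u)\cap A_\sigma(w)}\nabla_{u,c}f(\sigma)\,\nabla_{w,c}f(\sigma).
\]
\end{lemma}

Each product in $\mathcal{C}$ will be split unequally between the parent and the child. For $c\in A_\sigma(u)$, let $K_\sigma(u,c)$ be the set of children $w$ of $u$ with $c\in A_\sigma(w)$. The \emph{rank} of such a child is
\[
r_\sigma(u,w,c)=\#\big\{y\in K_\sigma(u,c):\ y\ne w,\ \{y,w\}\notin E,\ |A_\sigma(y)|\le|A_\sigma(w)|\big\}.
\]
We set the rank to $0$ if $c\notin A_\sigma(u)\cap A_\sigma(w)$. The first of the next two lemmas limits the charge to the parent, and the second limits the charge to the child.

\begin{lemma}\label{lem:parent}
For all $\sigma$, $u$ and $c\in A_\sigma(u)$,
\[
\sum_{w\in K_\sigma(u,c)}\frac1{r_\sigma(u,w,c)+D}\le20L .
\]
\end{lemma}

\begin{lemma}\label{lem:child}
Let $m=(w,b,c)$ be a move and let $u$ be a parent of $w$. For every $g:\Omega_m\to\mathbb{R}$,
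\[
\sum_{\sigma\in\Omega_m}r_\sigma(u,w,c)\,g(\sigma)^2\le2Q_m(g).
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{th:gap}, given the lemmas]
Let $\theta=1280L/\ell$. Consider a term of $\mathcal{C}$ in which $u$ is the parent and $w$ is the child. With $t=\theta\,(r_\sigma(u,w,c)+D)$, we have
\[
2\,\nabla_{u,c}f\,\nabla_{w,c}f\ \ge\ -t^{-1}(\nabla_{u,c}f)^2-t\,(\nabla_{w,c}f)^2 .
\]
By Lemma~\ref{lem:parent}, the total coefficient that a move receives in the role of the parent is at most $20L/\theta=\ell/64$. A vertex has at most $D$ parents, so Lemma~\ref{lem:child} gives
\[
-\mathcal{C}\ \le\ \sum_m\Big[\Big(\frac\ell{64}+\theta D^2\Big)\|g_m\|^2+2\theta D\,Q_m(g_m)\Big]
\ \le\ \sum_m\Big[\frac\ell{32}\|g_m\|^2+\frac14Q_m(g_m)\Big].
\]
The last step uses $\theta D\le0.064$, from \eqref{eq:par}. Combining this with Lemma~\ref{lem:bochner}, Theorem~\ref{th:hardy} and \eqref{eq:dir},
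\[
\sum_\sigma(\cL f)^2\ \ge\ \sum_m\Big[\frac14Q_m(g_m)-\frac\ell{32}\|g_m\|^2\Big]\ \ge\ \frac\ell{32}\sum_m\|g_m\|^2\ =\ -\frac\ell{16}\sum_\sigma f\,\cL f .
\]
Taking $f$ to be an eigenfunction shows that every nonzero eigenvalue of $-\cL$ is at least $\ell/16$. The dynamics is irreducible because $k\ge2D+2$ \cite[Section~2]{HVV}. Hence $\gamma\ge\ell/(16nk)=e^{-\Delta/k}/(800n)$.

The heat-bath chain performs each move with at least the same probability, so its gap is no smaller. Both transition matrices are averages of positive semidefinite single-site updates. The standard bound $\Tmix=O(\gamma^{-1}\ln|\Omega|)$ and $|\Omega|\le k^n$ now give the mixing time.
\end{proof}

\subsection{Proofs of Lemmas~\ref{lem:parent} and~\ref{lem:child}}

\begin{proof}[Proof of Lemma~\ref{lem:parent}]
List $K_\sigma(u,c)$ as $w_1,w_2,\dots$ in nondecreasing order of $|A_\sigma(\cdot)|$. The first $2D$ terms contribute at most $2$. Divide the remaining indices into blocks $(M/2,M]$ with $M=4D,8D,\dots$.

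The first $M$ vertices of the list span at most $DM$ edges. So at most $4D$ vertices of a block are adjacent to $M/4$ or more of their predecessors in the list, and these contribute at most $4$. Every other vertex of the block has rank at least $M/4$, and together they contribute at most $2$. Since $\Delta/D\le Le^L\le e^{2L}$, there are at most $2L/\ln2$ blocks. The total is at most $2+12L/\ln2\le20L$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:child}]
The left side is the sum of $g(\sigma)^2$ over pairs $(\sigma,y)$ with $y$ counted by $r_\sigma(u,w,c)$. For such a pair put $\tau=\sigma^{y,c}$. Since $y$ is neither $w$ nor a neighbor of $w$, we have $\tau\in\Omega_m$ and $A_\tau(w)=A_\sigma(w)$. Now use
\[
g(\sigma)^2\le2\big(g(\sigma)-g(\tau)\big)^2+2g(\tau)^2 .
\]
Each unordered pair $\{\sigma,\tau\}$ occurs at most once, so the first terms sum to at most $2\cE_m(g)$.

For the second terms, recall that $c\in A_\sigma(u)$. Thus $y$ is the only neighbor of $u$ with color $c$ in $\tau$, and $\tau$ determines $y$. The former color of $y$ has at most $|A_\tau(y)|\le|A_\tau(w)|$ possible values. So the second terms sum to at most $2\sum_\tau|A_\tau(w)|\,g(\tau)^2$.
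\end{proof}

\section{Hardness beyond the threshold}\label{sec:hard}

We now prove Theorem~\ref{th:hard}. Assume $\eps\le1$, and let $\beta=1+\eps/2$ and $L=\ln(k/D)$. Fix an integer $s\ge4$ with $\beta(1-1/s)>1$, and put $b=\max\{1,\lfloor D/s\rfloor\}$. Implied constants depend only on $\eps$. The notation $o(\cdot)$ refers to $k/D\to\infty$ and is uniform in the input graph. Note that $\ln(k/b)=L+O(1)$.

The basic gadget rewards a group of cliques for using few colors in total.

\begin{lemma}\label{lem:connector}
Given at most $s$ disjoint cliques of size $b$, one can attach a graph, called a \emph{connector}, by exactly one edge to each of their vertices, so that:
\begin{enumerate}
\item the vertices of the connector have degree at most $\Delta$, and can be ordered after the cliques so that each has at most $D$ earlier neighbors;
\item for some number $z$, each coloring of the cliques that uses $r$ colors in total has $z\big(1-(1+o(1))r/k\big)$ extensions to the connector.
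\end{enumerate}
\end{lemma}

If $D\ge s$, a single vertex joined to all the cliques will do, with $z=k$. The case $2\le D<s$ is proved in Section~\ref{sec:left}.

We use two standard facts. First, for some $\delta>0$ it is NP-hard to estimate the vertex cover number $\tau(H)$ of an $h$-vertex graph $H$ within $\delta h$, even if $H$ is $2$-degenerate and has maximum degree $3$. For cubic graphs see \cite{AK,BK}. Subdividing every edge twice makes a cubic graph $2$-degenerate and increases $\tau$ by exactly the number of edges. Second, there are constants $d_0,\eta>0$ and polynomial-time constructible multigraphs $\Gamma$ of degree $d_0$, on any number $h$ of vertices, in which every set $X$ has at least $\eta\min\{|X|,h-|X|\}$ outgoing edges \cite[Lemma 2.1]{Dinur}. We place $\Gamma$ on $V(H)$.

\subsection{The reduction}

Let $M$ be a large constant. For each $v\in V(H)$, create a set $B_v$ of $M$ \emph{hubs} and one further node $x_v$. Define weighted tuples of nodes, of three kinds:
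\begin{enumerate}
\item[(a)] every tuple in $B_v^{\,s}$, with weight $\beta/(sM^{s-1})$;
\item[(b)] for each edge $uv$ of $\Gamma$, every pair in $B_u\times B_v$, with weight $24/(\eta M^2)$;
\item[(c)] every pair in $\{x_v\}\times B_v$, with weight $\beta/M$.
\end{enumerate}
Write $\beta_J$ for the weight of a tuple $J$, and $\beta_*=\sum_J\beta_J=O(h)$. For large $M$, the tuples containing any one node have total weight at most $1+3\eps/4$.

To build $G$, replace each node by a clique of size $b$. For each edge $uv$ of $H$, join the cliques of $x_u$ and $x_v$ completely. For each tuple $J$, attach $\lfloor\beta_JkL\rfloor$ connectors to the cliques that occur in $J$.

A clique vertex has degree at most $(1+3\eps/4)kL+4b\le\Delta$. List the cliques of the $x_v$ in a degeneracy order of $H$, then the cliques of the hubs, and then the connectors. Since $3b-1\le D$, this shows that $G$ is $D$-degenerate. For fixed $k,D,\eps$, the size of $G$ is linear in $h$.

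A \emph{configuration} $R$ gives each node $i$ a set $R_i$ of $b$ colors, with $R_{x_u}\cap R_{x_v}=\emptyset$ for all $uv\in E(H)$. By Lemma~\ref{lem:connector},
\begin{equation}\label{eq:Z}
Z(G)=Z_0\,e^{o(bLh)}\sum_R\exp\Big(-L\sum_J\beta_J\Big|\bigcup_{i\in J}R_i\Big|\Big).
\end{equation}
Here $Z_0$ is the product of the factors $z$ and of one factor $b!$ per node, so it is easy to compute.

For each color, split the nodes that carry it into connected components, two nodes being adjacent if they occur in a common tuple. We call these components \emph{clusters}. Every node lies in exactly $b$ clusters. For a set of nodes $C$, let $\varphi_J(C)$ be the fraction of the entries of $J$ that lie in $C$, and define
\[
\partial(C)=\sum_J\beta_J\big(\one[\varphi_J(C)>0]-\varphi_J(C)\big).
\]
A tuple meets at most one cluster of each color. Hence
\begin{equation}\label{eq:energy}
\sum_J\beta_J\Big|\bigcup_{i\in J}R_i\Big|=b\beta_*+\sum_{C}\partial(C),
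\end{equation}
where $C$ runs over the clusters of $R$. The next two lemmas bound the entropy and the energy of a configuration.

\begin{lemma}\label{lem:entropy}
The number of configurations with $p$ clusters is at most $e^{Lp+O(bh)}$.
\end{lemma}

\begin{lemma}\label{lem:energy}
If $M$ is large enough, every configuration satisfies
\[
\sum_C(\partial(C)-1)\ge b\big((\beta-1)\tau(H)-4\big).
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{th:hard}, given the lemmas]
Write $\tau=\tau(H)$. There are $O(bh)$ possible values of $p$. So \eqref{eq:Z}, \eqref{eq:energy} and the two lemmas give
\[
\ln\big(Z(G)/Z_0\big)\le-bL\big(\beta_*+(\beta-1)\tau-4\big)+o(bLh).
\]
For a lower bound, take a minimum vertex cover of $H$. Give one fixed color set to all hubs and to all $x_v$ with $v$ outside the cover. Give the remaining $x_v$, one at a time, sets disjoint from the fixed set and from the sets of their neighbors in $H$. There are at least $\binom{k-4b}{b}^{\tau}\ge e^{bL\tau-O(bh)}$ ways to do this, and in each of them the left side of \eqref{eq:energy} equals $b\beta_*+b\beta\tau$. Altogether,
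\[
-\frac{\ln(Z(G)/Z_0)}{bL}=\beta_*+\frac\eps2\,\tau+o(h)+O(1).
\]
Choose $K$ so that the term $o(h)$ is at most $\eps\delta h/8$ in absolute value. Choose $c$ so that $cn\le bL\eps\delta h/8$. An approximation of $Z(G)$ within $e^{cn}$ then determines $\tau$ within $\delta h$ for all large $h$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:energy}}

Fix a cluster $C$, and define
\[
\alpha_v=\frac{|C\cap B_v|}{M},\qquad t=\sum_v\alpha_v,\qquad X=\{v:\alpha_v>1/2\},\qquad Y=\{v:x_v\in C\}.
\]
The set $Y$ is independent in $H$, so $|Y|\le h-\tau$. Call $C$ \emph{giant} if $|X|>h/2$.

The tuples of kind (a) in $B_v$ contribute
\[
\chi(\alpha_v)=\frac{\beta M}{s}\big(1-(1-\alpha_v)^s-\alpha_v\big)
\]
to $\partial(C)$. The function $\chi$ is concave and vanishes at $0$ and $1$. As $M\to\infty$, we have $\chi(1/M)\to\beta(1-1/s)>1$ and $\chi(1/2)\to\infty$. Thus, for large $M$, concavity gives
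\[
\chi(\alpha_v)\ge2\min\{\alpha_v,1-\alpha_v\}+\one[0<\alpha_v\le1/2].
\]
An edge $uv$ of $\Gamma$ with $u\in X$ and $v\notin X$ contributes at least $(12/\eta)\,\alpha_u(1-\alpha_v)\ge3/\eta$. So kind (b) contributes at least $3\min\{|X|,h-|X|\}$. Since $\big|t-|X|\big|\le\sum_v\min\{\alpha_v,1-\alpha_v\}$, kinds (a) and (b) together contribute at least
\begin{equation}\label{eq:rigid}
\begin{cases}1+2t&\text{if $C$ is not giant and $t>0$,}\\ h-t&\text{if $C$ is giant.}\end{cases}
\end{equation}
Kind (c) contributes $\frac\beta2\sum_v|\one[v\in Y]-\alpha_v|$.

Put $a_1=\beta/2-(\beta-1)(1-\tau/h)$, which lies in $[0,1]$, and $a_2=\beta/2-1$. We claim that
\begin{equation}\label{eq:dual}
\partial(C)-1\ \ge\ a_1t+a_2|Y|-\one[C\text{ is giant}].
\end{equation}
There are three cases.
\begin{itemize}
\item If $t=0$, then $|Y|\ge1$, and $\partial(C)-1=\frac\beta2|Y|-1\ge a_2|Y|$.
\item If $t>0$ and $C$ is not giant, then \eqref{eq:rigid} gives $\partial(C)-1\ge2t+\frac\beta2(|Y|-t)\ge a_1t+a_2|Y|$.
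\item If $C$ is giant, kind (c) contributes at least $\frac\beta2(h-|Y|)-\frac\beta2(h-t)$. By \eqref{eq:rigid} and $|Y|\le h-\tau$, we get $\partial(C)\ge\frac\beta2(h-|Y|)\ge a_1h+a_2|Y|\ge a_1t+a_2|Y|$.
\end{itemize}

Now sum \eqref{eq:dual} over the clusters. Both $t$ and $|Y|$ sum to $bh$, and $(a_1+a_2)h=(\beta-1)\tau$. A giant cluster has $t>h/4$, so there are at most $4b$ of them. \qed

\section{Leftover proofs}\label{sec:left}

\begin{proof}[Proof of Lemma~\ref{lem:bochner}]
Expand $(\cL f(\sigma))^2$ as a sum over ordered pairs of moves that can be performed at $\sigma$. There are three types of pairs.

Suppose both moves are at the same vertex $w$. Fix the other colors, and let $f_1,\dots,f_r$ be the values of $f$ on the $r$ colors available at $w$. Then
\[
\sum_i\Big(\sum_j(f_j-f_i)\Big)^2=\frac r2\sum_{i,j}(f_j-f_i)^2 .
\]
So these pairs contribute $\frac12\sum_m\sum_{\sigma\in\Omega_m}|A_\sigma(w)|\,g_m(\sigma)^2$, where $w$ is the vertex of $m$.

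The pairs that give the same color to two adjacent vertices contribute $\mathcal{C}$.

Every remaining pair spans a square of four proper colorings, with values $f_{00},f_{10},f_{01},f_{11}$. Summing the product of the two gradients over the four corners gives $(f_{11}-f_{10}-f_{01}+f_{00})^2$. Each square is counted twice in the sum over ordered pairs. It appears four times in $\sum_m\cE_m(g_m)$, once for each direction of each of its two moves. So these pairs contribute $\frac12\sum_m\cE_m(g_m)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:connector} for $2\le D<s$]
Here $b=1$ and $L=\ln k-O(1)$. We refer to the one-vertex cliques as ports. For one or two ports, a single vertex is a connector.

Suppose we have a connector for $j$ ports. Take $j$ new vertices, called terminals, and attach $\lfloor\beta kL\rfloor$ copies of that connector to them. Call the resulting graph $Q$. Up to a common factor, the number of colorings of $Q$ that use exactly $r$ colors on the terminals is $k^{r-\beta r+o(1)}$. Since $\beta>1$, in a uniform coloring of $Q$ all terminals agree with probability $1-o(1)$.

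Now join each of at most $2j$ ports to a terminal, with at most two ports per terminal. Fix a coloring of the ports with $r$ colors. By symmetry, each terminal has a uniform color, whether we condition on all terminals agreeing or on the complementary event. The probability that some terminal clashes with one of its ports is therefore exactly $r/k$ in the first case, and at most $2j/k$ in the second. Overall it is $(1+o(1))r/k$, which proves (2) with $z=Z(Q)$.

For (1), a terminal has degree at most $\beta kL+2\le\Delta$. Order the terminals first and the copies of the smaller connector after them. Then every vertex has at most two earlier neighbors. After $O(1)$ doublings we reach $s$ ports.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:entropy}]
Order the $O(h)$ nodes, and say that a cluster is \emph{led} by its first node. First specify the number $p_i\le b$ of clusters led by each node $i$, in $e^{O(bh)}$ ways. Next specify their colors. For node $i$ the number of choices is at most $k^{p_i}/p_i!\le(k/b)^{p_i}e^b$.

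Finally, explore all clusters from their leaders in breadth-first order. At each of the $O(bh)$ pairs consisting of a node and one of its colors, record which of the $O(1)$ adjacent nodes carry that color. These data determine the configuration. The total count is at most $(k/b)^pe^{O(bh)}=e^{Lp+O(bh)}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:threshold}]
If $\Delta\le(1-\eps)kL$, then $ke^{-\Delta/k}\ge De^{\eps L}$, so \eqref{eq:hyp} holds once $L$ is large. A starting coloring can be found greedily, and $e^{\Delta/k}\le k$. Hence Theorem~\ref{th:gap} gives a sampler that runs in time polynomial in $n$, $k$ and the logarithm of the inverse error.

Any approximate sampler for our class yields an FPRAS, by the method of \cite{JVV}. Indeed, let $G_i$ be the subgraph induced by the first $i$ vertices, which again belongs to the class. Then $Z(G_i)/Z(G_{i-1})$ is the expected number of colors absent from the parents of the $i$-th vertex in a uniform coloring of $G_{i-1}$. This random variable lies in $[k-D,k]$, so each ratio can be estimated from polynomially many samples. This proves the first part, and with Theorem~\ref{th:hard} it proves the second.
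\end{proof}

We close by checking that the gap in Theorem~\ref{th:gap} has the right order. Let $G$ be a star with $\Delta$ leaves, together with any number of isolated vertices. Let $f$ be the indicator that the center has color $1$. The expected number of other colors available at the center is $(k-1)(1-\frac1{k-1})^\Delta$. So the Rayleigh quotient of $f$ for $-\cL$ is $k(1-\frac1{k-1})^\Delta\le ke^{-\Delta/k}$, and $\gamma\le e^{-\Delta/k}/n$.

\begin{thebibliography}{99}
\small
\bibitem{AK} P.~Alimonti and V.~Kann. Some APX-completeness results for cubic graphs. \emph{Theoret. Comput. Sci.} 237 (2000).
\bibitem{BK} P.~Berman and M.~Karpinski. On some tighter inapproximability results. \emph{Proc. ICALP} (1999).
\bibitem{BVVW} N.~Bhatnagar, J.~Vera, E.~Vigoda and D.~Weitz. Reconstruction for colorings on trees. \emph{SIAM J. Discrete Math.} 25 (2011).
\bibitem{BCDP} A.-S.~Boudou, P.~Caputo, P.~Dai Pra and G.~Posta. Spectral gap estimates for interacting particle systems via a Bochner-type identity. \emph{J. Funct. Anal.} 232 (2006).
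\bibitem{CL} X.~Chen and K.~Liu. A spectral local-to-global principle for spin systems on graphs with girth at least five. arXiv:2608.25491.
\bibitem{DSC} P.~Diaconis and L.~Saloff-Coste. Logarithmic Sobolev inequalities for finite Markov chains. \emph{Ann. Appl. Probab.} 6 (1996).
\bibitem{Dinur} I.~Dinur. The PCP theorem by gap amplification. \emph{J. ACM} 54 (2007).
\bibitem{DV} M.~Donsker and S.~R.~S.~Varadhan. Asymptotic evaluation of certain Markov process expectations for large time, I. \emph{Comm. Pure Appl. Math.} 28 (1975).
\bibitem{DF} M.~Dyer and A.~Frieze. Randomly coloring graphs with lower bounds on girth and maximum degree. \emph{Random Structures Algorithms} 23 (2003).
\bibitem{Finner} H.~Finner. A generalization of H\"older's inequality and some probability inequalities. \emph{Ann. Probab.} 20 (1992).
\bibitem{GSV} A.~Galanis, D.~\v{S}tefankovi\v{c} and E.~Vigoda. Inapproximability for antiferromagnetic spin systems in the tree nonuniqueness region. \emph{J. ACM} 62 (2015).
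\bibitem{GalZ} A.~Galanis and X.~Zhang. Sampling colourings of $G(n,d/n)$ down to non-reconstruction. arXiv:2611.40185.
\bibitem{GJMPPS} A.~G\"obel, M.~Jenssen, M.~Michelen, M.~Pappik, W.~Perkins and L.~Schiller. Preprint (2026), as described in \cite{CL}.
\bibitem{GuoZ} H.~Guo and X.~Zhang. Approximating spin systems on planar graphs. arXiv:2608.06172.
\bibitem{HVV} T.~Hayes, J.~Vera and E.~Vigoda. Randomly coloring planar graphs with fewer colors than the maximum degree. \emph{Random Structures Algorithms} 47 (2015); arXiv:0706.1530.
\bibitem{JMV} V.~Jain, C.~Mizgerd and E.~Vigoda. Sampling colorings close to the maximum degree: non-Markovian coupling and local uniformity. arXiv:2604.11938.
\bibitem{JVV} M.~Jerrum, L.~Valiant and V.~Vazirani. Random generation of combinatorial structures from a uniform distribution. \emph{Theoret. Comput. Sci.} 43 (1986).
\bibitem{Jonasson} J.~Jonasson. Uniqueness of uniform random colorings of regular trees. \emph{Statist. Probab. Lett.} 57 (2002).
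\bibitem{KKO} Y.~Kondratiev, T.~Kuna and N.~Ohlerich. Spectral gap for Glauber type dynamics for a special class of potentials. \emph{Electron. J. Probab.} 18 (2013).
\bibitem{MP} E.~Mossel and Y.~Peres. Information flow on trees. \emph{Ann. Appl. Probab.} 13 (2003).
\bibitem{Sly09} A.~Sly. Reconstruction of random colourings. \emph{Comm. Math. Phys.} 288 (2009).
\bibitem{Sly10} A.~Sly. Computational transition at the uniqueness threshold. \emph{Proc. FOCS} (2010).
\bibitem{SZ} A.~Sly and Y.~Zhang. The Glauber dynamics of colorings on trees is rapidly mixing throughout the nonreconstruction regime. \emph{Ann. Appl. Probab.} 27 (2017).
\bibitem{TVVY} P.~Tetali, J.~Vera, E.~Vigoda and L.~Yang. Phase transition for the mixing time of the Glauber dynamics for coloring regular trees. \emph{Ann. Appl. Probab.} 22 (2012).
\bibitem{Weitz} D.~Weitz. Counting independent sets up to the tree threshold. \emph{Proc. STOC} (2006).
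\end{thebibliography}

\end{document}
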